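\documentclass[11pt, reqno]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\fol}{\mathcal{F}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Atype}[1]{\mathsf{A}_{#1}}
\newcommand{\Ctype}[1]{\mathsf{C}_{#1}}
\newcommand{\Itype}[1]{\mathsf{I}_2(#1)}

\title{Singular Riemannian foliations of codimension two on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C12, 53C40}
\keywords{Singular Riemannian foliation, polar foliation, Clifford system, isoparametric hypersurface}

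\begin{document}
\begin{abstract}\noindent
We classify singular Riemannian foliations of codimension two on round spheres of dimension at least $64$. Each of them is polar, or is composed from a Clifford system and a family of isoparametric hypersurfaces.
\end{abstract}
\maketitle

\section{Introduction}

A singular Riemannian foliation is a partition of a Riemannian manifold into connected, locally equidistant submanifolds, called leaves, whose tangent spaces are spanned by smooth vector fields. It is polar if every point lies on a submanifold that meets all leaves orthogonally. Foliations of round spheres are the local models for all the others.

Radeschi \cite{Rad14} found a large family of non-polar examples. A Clifford system $C=(P_0,\dots,P_m)$ on $\RR^{2l}$ consists of anticommuting symmetric involutions. If $l>m+1$, then
\[
\pi_C\colon\sph^{2l-1}\to\RR^{m+1},\qquad \pi_C(p)=\bigl(\langle P_0p,p\rangle,\dots,\langle P_mp,p\rangle\bigr),
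\]
maps onto the unit disc with connected fibres. For any singular Riemannian foliation $\fol_0$ of $\sph^m$, the sets $\pi_C^{-1}(rL)$, with $0\le r\le1$ and $L\in\fol_0$, form a singular Riemannian foliation $\fol_0\circ\fol_C$ of codimension $\operatorname{codim}\fol_0+1$. It is called a \emph{composed foliation}.

We prove that, in high dimension, this construction accounts for every non-polar foliation of codimension two.

\begin{mainthm}
Let $\fol$ be a singular Riemannian foliation of codimension $2$ on the round sphere $\sph^n$, $n\geq64$. Then either $\fol$ is polar, or $n=2l-1$ and $\fol=\fol_0\circ\fol_C$ for a Clifford system $C=(P_0,\dots,P_m)$ on $\RR^{2l}$ and a codimension one foliation $\fol_0$ of $\sph^m$. In the second case $\fol$ appears in Table~\ref{T:cases}.
\end{mainthm}

\renewcommand{\arraystretch}{1.6}
\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
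Case&$\fol_0$&Weyl group&Multiplicities&Leaf space\\
\hline\hline
$1$&points of $\sph^1$&$\Atype1$&$l-2$&hemisphere\\
\hline
$2$&concentric spheres&$\Atype1\times\Atype1$&$m-1,\ l-m-1$&quarter sphere\\
\hline
$3$&isoparametric, $g=2,3,4,6$&$\Itype g\times\Atype1$&$m_1,\ m_2,\ l-m-1$&$\Delta(2,2,g)$\\
\hline
\end{tabular}
\medskip
\caption{Non-polar foliations of codimension $2$ on $\sph^{2l-1}$, $l>32$. All leaf spaces have curvature $4$. In case $3$ the hypersurfaces of $\fol_0$ have $g$ principal curvatures, of multiplicities $m_1,m_2$, and $\Delta(2,2,g)$ is the triangle with angles $(\frac\pi2,\frac\pi2,\frac\pi g)$.}
\label{T:cases}
\end{table}

Both alternatives are explicit. A polar foliation of codimension two on a sphere is homogeneous if it is irreducible \cite{Tho91}. Otherwise it is a join of foliations of codimension at most one. It follows from the theorem that on even-dimensional spheres of dimension at least $64$ every foliation of codimension two is polar. By pulling back along the Hopf fibrations, the theorem also applies to $\mathbb{CP}^k$ for $k\geq32$ and to $\mathbb{HP}^k$ for $k\geq16$.

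Some bound on $n$ is necessary: the orbits of $\mathsf{Spin}(9)$ on $\RR^9\oplus\RR^{16}$ form a non-polar foliation of codimension two on $\sph^{24}$. We do not claim that $64$ is optimal, and we do not classify the foliations in lower dimensions.

Foliations of codimension one on spheres are the families of isoparametric hypersurfaces. Their study goes back to Cartan \cite{Car39} and M\"unzner \cite{Mun80,Mun81}; the results we need are recalled in \S\ref{S:iso}. In higher codimension the polar foliations are understood. Their classification on all compact rank one symmetric spaces was recently completed by Dom\'inguez-V\'azquez, Mendes and Radeschi \cite{DMR26}, whose inhomogeneous example on the Cayley plane is built from a composed foliation.

Much less is known without polarity. There are classifications of the regular foliations of spheres \cite{LW16}, of those with leaves of dimension at most three \cite{Rad12}, and of those defined by quadratic polynomials \cite{MR20}. Radeschi \cite{Rad14} classified the foliations whose leaf space is a sphere or a hemisphere of curvature $4$, which covers case $1$ of Table~\ref{T:cases}. For group actions, codimension two was treated by Straume \cite{Str94}, and all orbifold quotients by Gorodski and Lytchak \cite{GL16}. These two works rest on representation theory, which is not available here.

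Our strategy is as follows. As in \cite{DMR26}, we divide into cases according to the shape of the leaf space and compare focal points with the geometry of the quotient. Jacobi fields in a sphere are trigonometric polynomials, and this forces the leaf space to be round whenever it is a good orbifold. The central step is an estimate at a corner of the leaf space: we compute the class of one vector bundle over a real projective space in two ways, and so bound the multiplicities by a Radon--Hurwitz number. Together with a cohomological argument, this leaves only the leaf spaces in Table~\ref{T:cases}. For these, $\fol$ refines an isoparametric family with four principal curvatures. That family comes from a Clifford system $C$, and we show that the leaves of $\fol$ are unions of fibres of $\pi_C$.

The use of $KO(\RP^j)$ for families of symmetric matrices goes back to Adams, Lax and Phillips \cite{ALP}, and our estimate is related in spirit to Stolz's theorem on multiplicities \cite{Sto99}. The cohomological argument is modelled on the Wang sequence, on Browder's study of fibrations of spheres \cite{Bro63}, and on \cite{Mun81}.

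Section~\ref{S:prelim} collects the background. Section~\ref{S:jacobi} studies Jacobi fields, and Section~\ref{S:corner} proves the estimate at a corner. Sections~\ref{S:bad} and~\ref{S:irred} exclude bad orbifolds and irreducible Weyl groups. Section~\ref{S:red} treats reducible Weyl groups and concludes the proof.

\section{Preliminaries}\label{S:prelim}

\subsection{The Radon--Hurwitz number}
If $k$ is an odd multiple of $2^{4a+b}$ with $0\le b\le3$, put $\rho(k)=8a+2^b$. A Clifford system $(P_0,\dots,P_m)$ on $\RR^{2l}$ exists only if $m\le\rho(l)$. We write $P_w=\sum w_iP_i$ for $w\in\RR^{m+1}$.

The odd multiples of $1,2,4,\dots,64$ have $\rho=1,2,4,8,9,10,12$, and the odd multiples of $2^s$ have $\rho\le2s+2$. Hence
\begin{equation}\label{E:rho}
5\rho(k)\le k\qquad\text{for all }k>32.
\end{equation}

Let $\eta$ be the tautological line bundle over $\RP^j$. We use two theorems of Adams \cite{Ad62,Ad65}. First, $k(\eta-1)=0$ in $KO(\RP^j)$ if and only if $j<\rho(k)$. Second, vector bundles over $\RP^j$ with fibre homotopy equivalent sphere bundles have the same class in $KO(\RP^j)$.

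\subsection{Isoparametric hypersurfaces}\label{S:iso}
An isoparametric hypersurface of $\sph^d$ has $g\in\{1,2,3,4,6\}$ distinct principal curvatures. Their multiplicities alternate between two values $m_1,m_2$, and $2(d-1)=g(m_1+m_2)$ \cite{Mun80,Mun81}. We need the following facts.
\begin{enumerate}[(I1)]
\item If $g=3$, then $m_1=m_2\in\{1,2,4,8\}$. If $g=6$, then $m_1=m_2\in\{1,2\}$ \cite{Car39,Mun81,Ab83}.
\item If $g=4$ and $\{m_1,m_2\}$ is neither $\{2\}$ nor $\{4,5\}$, the hypersurface is a level set of $|\pi_C|$ for a Clifford system $C$, and its multiplicities are $m$ and $l-m-1$ \cite{FKM,Sto99,CCJ,Imm08,Chi20}. In particular, if $g=4$ and $m_1,m_2\geq2$ have the same parity, then $m_1=m_2=2$.
\end{enumerate}
In (I2) one focal submanifold is $M_+=\pi_C^{-1}(0)$, with normal spaces $\nu_qM_+=\{P_wq:w\in\RR^{m+1}\}$. The other one, $M_-$, is the union of the great spheres $\sph_w=\{p\in\sph^{2l-1}:P_wp=p\}$ over the unit vectors $w$. Each $\sph_w$ has dimension $l-1$.

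We also need a topological version of M\"unzner's formula.
\begin{enumerate}[(I3)]
\item[(I3)] Suppose that $\sph^n$ is the union of two disc bundles along their common boundary $B$, and that their sphere fibres have dimensions $m_+>m_-\geq2$. Then either $n-1=m_++m_-$, or $m_++m_-$ is odd and $n-1=2(m_++m_-)$.
\end{enumerate}
Indeed, by Grove and Halperin \cite{GH87} the homotopy fibre of $B\to\sph^n$ has the rational type of $\sph^{m_+}\times\sph^{m_-}\times\Omega\sph^{m_++m_-+1}$. It is also homotopy equivalent to $B\times\Omega\sph^n$. Comparing the two rational cohomology rings modulo nilpotent elements gives (I3).

\subsection{The leaf space}
From now on $\fol$ is a singular Riemannian foliation of codimension $2$ on $\sph^n$, with $n\geq64$, and $\sigma\colon\sph^n\to X$ is the projection to the leaf space. When $n$ is odd we put $l=(n+1)/2$, so that $l>32$. The antipodal map takes leaves to leaves. The infinitesimal foliation at a point $p$ has codimension one in the unit sphere of $\nu_pL_p$. It is therefore isoparametric, with $2$-dimensional sections.

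\begin{lemma}\label{L:disc}
The leaves of $\fol$ are closed, and $X$ is a Riemannian orbifold of curvature at least $1$. It is a disc with mirror boundary and no other orbifold points. The boundary corresponds to the singular leaves, and has at most three corners.
\end{lemma}
\begin{proof}
A regular Riemannian foliation of a sphere has leaves of dimension at most $7$ \cite{LW16}, so $\fol$ has singular leaves.

Singular leaves are images of regular ones under endpoint maps, so it suffices to show that the regular leaves are closed. Otherwise the leaf closures form a singular Riemannian foliation \cite{AR17} of codimension at most one. Codimension zero would make $\fol$ regular. In codimension one, some isoparametric hypersurface carries a Riemannian foliation of codimension one with dense leaves. Then it, or a double cover, has first Betti number at least $2$. But one of its multiplicities is at least $2$, so it is a sphere bundle over a simply connected focal submanifold and its fundamental group is cyclic. This is a contradiction.

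By \cite{LT10}, $X$ is a Riemannian orbifold, and its curvature is at least $1$ by O'Neill's formula. The fundamental group of the regular part of $\sph^n$ is normally generated by meridians of the strata of codimension two, and these can be chosen inside leaves. So the image of the regular part is a non-compact $2$-orbifold with trivial orbifold fundamental group, that is, an open disc. The singular leaves project to the boundary. The number of corners is bounded by the Gauss--Bonnet formula.
\end{proof}

A corner has \emph{order} $g$ if its angle is $\pi/g$, and we regard the other boundary points as having order $1$. Each edge of $X$ has a \emph{multiplicity}, namely $n-2$ minus the dimension of the leaves over it. There are no exceptional leaves, so at a boundary point of order $g$ the infinitesimal foliation has $g$ principal curvatures. Its multiplicities $m_1,m_2$ are those of the adjacent edges, and the leaf has codimension
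\[
c=2+\tfrac g2(m_1+m_2).
\]
The orbifold $X$ is \emph{bad} if it has exactly one corner, or exactly two corners and these have different orders. Otherwise it is \emph{good}: $X=\tilde X/\Gamma$, where $\tilde X$ is a Riemannian $2$-sphere and the \emph{Weyl group} $\Gamma$ is generated by reflections.

\subsection{Frames}\label{S:frames}
A \emph{frame} at $p$ is an orthonormal basis $(x,y)$ of a section $\fa\subset\nu_pL_p$ of the infinitesimal foliation. If $\sigma(p)$ has order $g$, the singular vectors of $\fa$ form $g$ lines, the \emph{walls}, and there is a corresponding orthogonal decomposition
\[
\nu_pL_p=\fa\oplus E_1\oplus\dots\oplus E_g .
\]
If $x$ lies in the $i$-th wall, then $(x,y')$ is a frame if and only if $y'$ is a unit vector in $\RR y\oplus E_i$.

By Lytchak's resolution theorem \cite{Lyt10}, the pairs $(p,\fa)$ form a manifold with a regular Riemannian foliation and leaf space $X$. Its horizontal geodesic flow transports a frame $(x,y)$ at $p$ to frames $(\gamma'(t),y(t))$ along $\gamma(t)=\cos t\,p+\sin t\,x$, continuously in the initial frame. The curve $\bar\gamma=\sigma\circ\gamma$ is a geodesic of the orbifold $X$. We call $\gamma$ \emph{regular} if it meets a regular leaf.

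\section{Jacobi fields along horizontal geodesics}\label{S:jacobi}

Let $\gamma$ be a regular horizontal geodesic. We recall some facts from \cite{Lyt09,LT10}. The normal Jacobi fields along $\gamma$ that are tangent to the leaves form an isotropic space $\mathcal W$ of dimension $n-2$. If $J$ is symplectically orthogonal to $\mathcal W$, then $f=\langle J,y\rangle$ solves the Jacobi equation $f''+Kf=0$ along $\bar\gamma$, where $K$ is the curvature of $X$. Every solution arises in this way.

Let $S_x$ be the shape operator of $L_{\gamma(0)}$ in the direction $x=\gamma'(0)$. For $0<t<\pi$,
\begin{equation}\label{E:focal}
\dim\ker(S_x-\cot t)=\bigl(n-2-\dim L_{\gamma(t)}\bigr)+
\begin{cases}1&\text{if $t$ is conjugate to $0$ along $\bar\gamma$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

By a \emph{form} of degree $d$ we mean a homogeneous polynomial of degree $d$ in $\cos t$ and $\sin t$.

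\begin{lemma}\label{L:forms}
There is an integer $e\geq1$ with the following properties.
\begin{enumerate}[\rm(a)]
\item Along a regular horizontal geodesic, $y=\mathbf y/\sqrt R$, where $\mathbf y$ is a vector-valued form of degree $e-1$ and $R=|\mathbf y|^2>0$. Every Jacobi field along $\bar\gamma$ equals $P/\sqrt R$ for a form $P$ of degree $e$.
\item Along any geodesic of $X$, every nonzero Jacobi field $f$ has exactly $e$ zeros in $(0,\pi]$ and satisfies $f(t+\pi)=(-1)^ef(t)$. For every frame, $y(t+\pi)=(-1)^{e-1}y(t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Normal Jacobi fields along $\gamma$ are forms of degree $1$ with values in a fixed $\RR^{n-1}$. Take the vector product of a basis of $\mathcal W$, and divide it by the greatest common divisor of its components. This gives a form $\mathbf y$ without zeros, proportional to $y$. Call its degree $e-1$. Then (a) holds for $\gamma$, with $P=\langle J,\mathbf y\rangle$.

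If $P\neq0$, then $\mathcal W+\RR J$ is Lagrangian. After a shift of $t$, its determinant is a multiple of $\det(\cos t-\sin t\,S)$ for a symmetric matrix $S$, so it has only real roots. It is divisible by $P$. Hence $P$ has $e$ real roots modulo $\pi$, and they are simple because $P/\sqrt R$ is a Jacobi field.

This proves (b) for $\gamma$. By continuity, every Jacobi field along every geodesic of $X$ is $\pi$-periodic up to sign. The number of its zeros in $(0,\pi]$ is therefore locally constant on the connected space of geodesics. So $e$ does not depend on $\gamma$, and (b) holds in general.
\end{proof}

Suppose that $\bar\gamma|_{[0,\pi]}$ starts at an interior point, avoids the corners, and meets the $i$-th edge $n_i$ times. Summing \eqref{E:focal} gives
\begin{equation}\label{E:count}
n-1=e+\sum_in_im_i .
\end{equation}

\begin{proposition}\label{P:round}
If $X$ is good, it has constant curvature $e^2$, and the forms $R$ are constant.
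\end{proposition}
\begin{proof}
All geodesics of $\tilde X$ are closed. By \cite{GG81} they are simple and have a common length $T$. By the Bott--Samelson theorem \cite[Ch.~7]{Bes78}, every nonzero Jacobi field is $T$-periodic with two zeros per period. Hence $T=2\pi/e$.

Consider a regular geodesic. Each form $P$ in Lemma~\ref{L:forms} is determined up to a factor by its zeros, and these form a $T$-periodic set. So $P(t+T)=\lambda P(t)$. Here $\lambda>0$ because $P/\sqrt R$ is $T$-periodic, and $\lambda=1$ because $P$ is bounded. Thus the forms $P$ fill a plane in $\operatorname{span}(1,\cos et,\sin et)$.

The Wronskian of two Jacobi fields is constant, so $R$ is proportional to the Wronskian of this plane, and the Wronskian determines the plane. After shifting $t$ and rescaling $R$, we may therefore assume that
\[
R=a_0+b_0\cos et,\qquad a_0^2-b_0^2=1,
\]
and that the plane is spanned by $P_1=\sin et$ and $P_2=b_0+a_0\cos et$. Put $h=\sqrt R$. The Jacobi fields $f_i=P_i/h$ have Wronskian $\pm e$, and $f_1^2+f_2^2=h^2$. Hence $h''+Kh=e^2h^{-3}$. Direct differentiation gives $h''+\frac{e^2}4h=\frac{e^2}4h^{-3}$. Therefore
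\[
K=\tfrac{e^2}4\bigl(1+3h^{-4}\bigr).
\]
So $h$ is the restriction of a function on $\tilde X$. Along each regular geodesic, the product of its maximum and its minimum is $1$.

Let $a\le1$ be the minimum of $h$ on $\tilde X$, attained at $z$. Along the geodesics from $z$ we have $h^2=a^2\cos^2\frac{et}2+a^{-2}\sin^2\frac{et}2$. The Jacobi field with $f(0)=0$ and $f'(0)=1$ is $f=a\sin(et)/(eh)$. Thus $f(\pi/e)=0$ and $|f'(\pi/e)|=a^2$. It follows that all geodesics from $z$ meet at time $\pi/e$. As the initial direction goes once around the unit circle, the final direction describes a closed curve in the unit circle with constant speed $a^2$. Hence $a^2$ is an integer, so $a=1$ and $h\equiv1$.
\end{proof}

\begin{corollary}\label{C:xi}
Suppose that $X$ is good. If $e=1$, then $\fol$ is polar. If $e=2$, then along a regular horizontal geodesic with initial frame $(x,y)$ we have
\[
y(t)=\cos t\,y+\sin t\,\xi,
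\]
where $\xi$ is a unit vector that is horizontal at both of the points $x,y\in\sph^n$.
\end{corollary}
\begin{proof}
If $e=1$, the O'Neill tensor $A$ vanishes, so $\fol$ is polar. If $e=2$, the formula for $y(t)$ holds because $R$ is constant. It shows that $\xi=y(\pi/2)$ is horizontal at $\gamma(\pi/2)=x$. If $\gamma(0)$ is regular, then $\xi=A_xy=-A_yx$, so by symmetry $\xi$ is also horizontal at $y$. If $\gamma(0)$ is singular, apply this at $\gamma(t)$ and let $t\to0$. Limits of horizontal vectors are horizontal.
\end{proof}

\section{Multiplicities at a corner}\label{S:corner}

The following estimate is our main tool. It does not require $X$ to be good.

\begin{proposition}\label{P:corner}
Suppose that $e$ is even. Let $v$ be a corner of order $g\in\{2,4\}$, with multiplicities $m_1,m_2$. Put
\[
j=\min(m_1,m_2)\ \text{ if }g=2,\qquad j=\max(m_1,m_2)\ \text{ if }g=4.
\]
Then all geodesics from $v$ reach the same point $v'\in\partial X$ at time $\pi/2$. Let $c,c'$ be the codimensions of the leaves $L,L'$ over $v,v'$, and put $2r=n+1-c-c'$.
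\begin{enumerate}[\rm(a)]
\item Every shape operator $S_x$ of $L$, $x\neq0$, has rank $2r$.
\item If the order of $v'$ is $g'=g/\kappa$ for an integer $\kappa$, then $j<\rho(c+\kappa r)$. In particular, if $g'=g$ and $c'=c$, then $j<\rho(l)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\bar\gamma$ be a geodesic from $v$, and $f$ a Jacobi field along it with $f(0)=0$. Since $g$ is even, $\bar\gamma(-t)=\bar\gamma(t)$, so $f$ is odd. Since $e$ is even, $f$ is $\pi$-periodic. Hence $f(\pi/2)=0$ for every initial direction, and $v'=\bar\gamma(\pi/2)$ does not depend on the direction. Some of these geodesics run along the boundary, so $v'\in\partial X$.

{\it Step 1: the normal spaces of $L'$.} The geodesic flow at time $\pi/2$ is $(q,x)\mapsto(x,-q)$. It embeds the unit normal bundle of $L$ into that of $L'$. Both are closed connected manifolds of dimension $n-1$, so this map is a diffeomorphism. Hence $(q,x)\mapsto x$ is a submersion onto $L'$.

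Fix $q\in L$ and put $\nu=\nu_qL$. The image of the differential of this submersion at $(q,x)$ is $(\nu\cap x^\perp)\oplus\operatorname{im}S_x$. So the normal space of $L'$ at $x$ is
\[
\nu'_x=\RR q\oplus\ker S_x .
\]
This proves (a). Let $W^\pm_x$ be the sum of the positive, respectively negative, eigenspaces of $S_x$. Then $W^\pm_{-x}=W^\mp_x$, both have dimension $r$, and
\begin{equation}\label{E:split}
\RR^{n+1}=\nu\oplus\nu'_x\oplus W_x^+\oplus W_x^- .
\end{equation}
We have $\nu'_{-x}=\nu'_x$. The infinitesimal foliations at $x$ and $-x$ agree on this space, because the antipodal map preserves $\fol$ and $-\mathrm{id}$ preserves every isoparametric foliation.

{\it Step 2: a family of frames.} We construct frames $(x(z),y(z))$ at $q$, for $z\in\sph^j$, such that $x$ and $y$ are continuous odd maps and $x$ takes values in one singular leaf of the infinitesimal foliation.

If $g=2$, then $\nu=\RR^{m_1+1}\oplus\RR^{m_2+1}$, and we take $x=(z,0)$ and $y=(0,z)$. If $g=4$, let $F$ be a singular leaf of codimension $j+1$ in the unit sphere of $\nu$. Its normal geodesics return to $F$ at time $\pi/2$. So the unit normal sphere of $F$ at any one point is a great sphere $\sph^j\subset F$, and we take $x(z)=z$. The normal bundle of $F$ descends to a bundle of rank $j+1$ over $\RP^j$. Its tensor product with $\eta$ has a unit section, since the rank exceeds the dimension. This section is the required odd normal field $y$.

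{\it Step 3: first computation of $\nu'$.} The spaces $\nu'_{x(z)}$ form a bundle $\nu'$ over $\RP^j$. Since $j<c-1$, the map $x$ is null-homotopic in the unit sphere of $\nu$. So $W^+$ has a global frame $u_1,\dots,u_r$ over $\sph^j$. The vectors $u_i(z)\pm u_i(-z)$ show that $W^+\oplus W^-\cong r(1+\eta)$ over $\RP^j$. By \eqref{E:split},
\begin{equation}\label{E:first}
\nu'=c'-r(\eta-1)\qquad\text{in }KO(\RP^j).
\end{equation}

{\it Step 4: second computation of $\nu'$.} Let $(x_\theta,y_\theta)$ be the frame $(x,y)$ rotated by the angle $\theta$. The walls of $\fa=\operatorname{span}(x,y)$ are spanned by the vectors $x_{\theta_i}$, where $\theta_i=i\pi/g$ and $1\le i\le g$. The corresponding spaces $E_i$ form bundles over $\RP^j$, and $\fa\cong2\eta$. Since $\nu$ is a fixed vector space,
\begin{equation}\label{E:Ei}
E_1+\dots+E_g=c-2\eta .
\end{equation}

Transport $(x_\theta,y_\theta)$ for time $\pi/2$. We obtain a frame $(-q,y'_\theta)$ at the point $x_\theta$, spanning a section $\fa'_\theta$. If $z$ is replaced by $-z$, then $y'_\theta=y_\theta(\frac\pi2)$ is replaced by $-y_\theta(-\frac\pi2)$. By Lemma~\ref{L:forms}(b) this is the same vector. So $\fa'_\theta$ is a trivial bundle over $\RP^j$. Following its walls continuously in $\theta$, we get a decomposition
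\[
\nu'_{x_\theta}=\fa'_\theta\oplus E'_1\oplus\dots\oplus E'_{g'}
\]
into bundles over $\RP^j$ whose isomorphism classes do not depend on $\theta$.

A geodesic is tangent to the boundary of $X$ at one time if and only if it is so at all times. Hence $q$ lies in a wall of $\fa'_\theta$ exactly when $\theta\in\frac\pi g\ZZ$. The geodesic flow of the orbifold is a diffeomorphism, so the position of $q$ relative to the walls changes strictly monotonically with $\theta$. We can therefore number the walls so that, for $\theta=\theta_i$, the vector $q$ lies in the wall with index $i$ modulo $g'$.

Now fix $\theta=\theta_i$. Transport is a homeomorphism from the frames at $q$ with first vector $x_\theta$ to the frames at $x_\theta$ with first vector $-q$. By \S\ref{S:frames}, this is a homeomorphism $\Phi_z$ from the unit sphere of $\RR y_\theta\oplus E_i$ to the unit sphere of $\RR y'_\theta\oplus E'_i$. As above, $\Phi_{-z}(-u)=\Phi_z(u)$. So the bundles $(\eta\oplus E_i)\otimes\eta$ and $1\oplus E'_i$ have isomorphic sphere bundles over $\RP^j$. By Adams' theorem, $E'_i=E_i\,\eta$ in $KO(\RP^j)$, where the index of $E'_i$ is read modulo $g'$. Summing over $1\le i\le g$ and using \eqref{E:Ei},
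\[
\kappa(\nu'-2)=c\,\eta-2 .
\]
Comparing with \eqref{E:first} gives $(c+\kappa r)(\eta-1)=0$, which proves (b).
\end{proof}

\section{Bad orbifolds}\label{S:bad}

\begin{theorem}\label{T:good}
The orbifold $X$ is good.
\end{theorem}

Suppose not. Choose boundary points $v_1,v_2$, of orders $g_1>g_2\geq1$, such that there is no other corner. Removing small balls around them leaves a strip with mirror sides. Hence $\sph^n$ is the union of tubular neighbourhoods of the leaves over $v_1$ and $v_2$. Their sphere fibres have dimensions
\[
m_+=1+\tfrac{g_1}2(m_1+m_2)>m_-=1+\tfrac{g_2}2(m_1+m_2)\geq2,
\]
so (I3) applies.

Suppose first that $(g_1,g_2)\neq(2,1),(4,2)$. Then $m_1=m_2$. By (I1) and (I2), this common value lies in $\{1,2,4,8\}$, and it is at most $2$ unless $g_1=3$. If it equals $1$, then $m_++m_-\le12$. Otherwise $m_++m_-$ is even and at most $42$. In both cases (I3) contradicts $n\geq64$.

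For the two remaining cases we evaluate \eqref{E:count} on a geodesic close to a geodesic $\beta$ that runs along an edge. The nearby geodesic crosses the mirror containing $\beta$ once for each zero of a Jacobi field, that is, $e$ times. Whenever $\beta$ passes a corner of order $g$, it also crosses the $g-1$ other mirrors through that corner. The antipodal map fixes each corner, so $\beta$ passes every corner the same number $k\geq1$ of times during time $\pi$.

\subsection{One corner, of order $2$}
There is a single edge, of multiplicity $m_1$ and length $\pi/k$. By \eqref{E:count} and (I3),
\[
n-1=e+(e+k)m_1\in\{3m_1+2,\ 6m_1+4\}.
\]
Since $m_1\geq10$, we get $(e,k)=(2,1)$ or $(4,2)$. Apply Proposition~\ref{P:corner} at $v_1$, where $j=m_1$ and $c=2m_1+2$.

If $(e,k)=(2,1)$, then $v'$ is the midpoint of the edge, $c'=m_1+2$ and $r=0$. So $m_1<\rho(2m_1+2)$. As $m_1\geq21$, this contradicts \eqref{E:rho}. If $(e,k)=(4,2)$, then $v'=v_1$ and $l=3m_1+3$. So $m_1<\rho(3m_1+3)$, which again contradicts \eqref{E:rho}.

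\subsection{Two corners, of orders $4$ and $2$}
Put $s=m_1+m_2$. Both corners have even order, so a geodesic along an edge stays in that edge, and the antipodal map preserves each edge. The geodesics not contained in the boundary form a connected family and cross the mirrors transversally. Hence the numbers $n_1,n_2$ in \eqref{E:count} do not depend on the geodesic.

Let $k_i$ be the value of $k$ for the $i$-th edge. Counting near the first edge gives $(n_1,n_2)=(e+k_1,3k_1)$. Counting near the second gives $(n_1,n_2)=(3k_2,e+k_2)$. Hence $k_1=k_2=k$ and $e=2k$. Both edges have length $\pi/2k$, and $n-1=k(3s+2)$. Since $m_++m_-=3s+2$, (I3) gives $k\le2$. We apply Proposition~\ref{P:corner} at $v_1$, where $c=2s+2$ and $j\geq s/2$.

If $k=1$, then $v'=v_2$, $c'=s+2$ and $r=0$. So $s/2<\rho(2s+2)$. As $s\geq21$, this contradicts \eqref{E:rho}.

If $k=2$, then $v'=v_1$, $l=3s+3$ and $r=s+1$. Let $x$ range over the unit vectors of a section at a point over $v_1$. Suppose first that $x$ lies in a wall. The corresponding geodesic of $X$ is reflected back at $v_2$ at time $\pi/4$. The Jacobi field vanishing at $0$ has exactly one zero in $(0,\pi/2)$, and by symmetry this zero is $\pi/4$. So for nearby geodesics from $v_1$, all conjugate points and all crossings of the boundary in $(0,\pi/2)$ occur close to time $\pi/4$. By \eqref{E:focal} and continuity, the nonzero eigenvalues of $S_x$ are $\pm1$. Thus $\tr S_x^2=\tr S_x^4=2r$ on the walls.

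By \eqref{E:focal}, these two traces are invariant under the dihedral group of order $8$. An invariant polynomial of degree $2$ or $4$ has the form $\alpha+\alpha'\cos4\theta$ on the unit circle. So both traces equal $2r$ for all $x$. Since $S_x$ has rank $2r$, its nonzero eigenvalues are always $\pm1$.

The tubes around the leaf over $v_1$ are therefore isoparametric, with four principal curvatures of multiplicities $s+1$ and $2s+1$. By (I2), $s+1\le\rho(3s+3)$, contradicting \eqref{E:rho}. This proves Theorem~\ref{T:good}.

\section{Irreducible Weyl groups}\label{S:irred}

By Theorem~\ref{T:good} and Proposition~\ref{P:round}, $\tilde X$ is a round sphere of curvature $e^2$, and $\Gamma$ is a finite reflection group in $\mathsf O(3)$. Let $N$ be the sum of the multiplicities of all mirrors in $\tilde X$, and put $\mu=N+1$. A geodesic segment of length $\pi/e$ crosses every mirror once, so \eqref{E:count} becomes
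\begin{equation}\label{E:mu}
n-1=e\mu .
\end{equation}

\begin{theorem}\label{T:irred}
If $\Gamma$ is irreducible, then $e=1$.
\end{theorem}

There are no corners of order $5$, so $\Gamma$ has type $\Atype3$ or $\Ctype3$, and $X$ is a triangle. We assume $e\geq2$.

\subsection{A derivation on the cohomology of the leaves}

\begin{lemma}\label{L:power}
The integer $e$ is a power of $2$.
\end{lemma}
\begin{proof}
We use coefficients in $\ZZ_2$. Cover $\sph^n$ by the preimages of the complements of the three closed edges of $X$. These open sets retract onto the corner leaves $L_{ij}$. Their pairwise intersections retract onto leaves $L_i$ over the edges, and their triple intersection onto a regular leaf $L$.

The inclusions induce maps $\pi_i\colon L\to L_i$ and $\pi_{ij}\colon L\to L_{ij}$. Up to homotopy these are fibre bundles, whose fibres are spheres $\sph^{m_i}$ and isoparametric hypersurfaces, respectively. Define operators on $H^*(L)$ by integration along the fibre followed by pullback:
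\[
\partial_i=\pi_i^*(\pi_i)_!,\qquad \partial_{ij}=\pi_{ij}^*(\pi_{ij})_! .
\]
Let $g$ be the order of the corner $ij$. In an isoparametric hypersurface with $g$ principal curvatures, the Bott--Samelson cycle made of $g$ alternating curvature spheres has degree one \cite{HPT88}. So both alternating products of $g$ factors $\partial_i,\partial_j$ equal $\partial_{ij}$.

The $\partial_i$ thus satisfy the braid relations. Consequently the product $D=\partial_{i_1}\cdots\partial_{i_s}$, taken over a reduced word for the longest element of $\Gamma$, does not depend on the word. It has degree $-N$. The word may be chosen to end with any letter, so $D$ vanishes on each $\pi_i^*H^*(L_i)$. It may also be chosen to begin with the longest element of any dihedral parabolic subgroup. So $D$ takes values in
\[
Q=\bigcap_{i<j}\pi_{ij}^*H^*(L_{ij}).
\]
Moreover $D$ is $Q$-linear.

We claim that $Du=1$ for some $u\in H^N(L)$. Choose a generic point $p$ and a horizontal geodesic from $p$ to $L$, of length less than $\pi/e$, which crosses every mirror once. It is a critical point of index $N$ for the energy on the space of paths from $p$ to $L$. At each crossing we may continue in any direction of the normal sphere $\sph^{m_i}$. The resulting broken geodesics form the Bott--Samelson cycle $Z$ of this critical point \cite{BS58}.

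By Wiesendorf's theorem \cite{Wie14}, a foliation with closed leaves whose leaf space is an orbifold quotient of a round sphere is $\ZZ_2$-taut. This means that the energy is a perfect Morse function, so $Z$ is not null-homologous in the path space. The path space fibres over $L$ with fibre $\Omega\sph^n$, and $N\le n-2$. Hence $Z$ defines a nonzero class in $H_N(L)$. By construction, evaluation on this class is $D\colon H^N(L)\to H^0(L)$. This proves the claim.

The claim shows that $1$ is in the image of each $(\pi_i)_!$ and each $(\pi_{ij})_!$. By the projection formula, all the maps $\pi_i^*$ and $\pi_{ij}^*$ are injective. The Mayer--Vietoris spectral sequence of our cover has three columns, and therefore
\[
E_2^{0,*}=Q,\qquad E_2^{2,*}=H^*(L)\Big/\sum_i\pi_i^*H^*(L_i).
\]
The spectral sequence is multiplicative, so $\delta=D\circ d_2$ is a derivation of $Q$, of degree $-\mu$.

It converges to $H^*(\sph^n)$, so $d_2\colon E_2^{0,s}\to E_2^{2,s-1}$ is onto for $s\le n-2$. Put $z_0=1$. By \eqref{E:mu} we can choose successively classes $z_k\in Q$ of degree $k\mu$, for $1\le k\le e-1$, with $d_2z_k=[z_{k-1}u]$. Then $\delta z_k=z_{k-1}$ and $\delta z_0=0$.

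For $0<k<e$, the product $z_kz_{e-k}$ has degree $n-1>\dim L$, so it vanishes. By the Leibniz rule,
\[
0=\delta^e(z_kz_{e-k})=\binom ek\qquad\text{in }\ZZ_2 .
\]
Hence $e$ is a power of $2$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:irred}}
By Lemma~\ref{L:power}, $e$ is even. Let $v$ be the corner of order $2$ for type $\Atype3$, and the corner of order $4$ for type $\Ctype3$. In $\tilde X$ we have $v'=\pm v$, so Proposition~\ref{P:corner} gives $1\le j<\rho(l)$. In particular $l$ is even. By \eqref{E:mu}, $2l=e\mu+2$, so $e$ is not divisible by $4$. Hence $e=2$ and $l=N+2$.

For type $\Atype3$, all six mirrors have the same multiplicity $m_1\in\{1,2,4,8\}$, and $l=6m_1+2$. Since $l>32$, we get $j=m_1=8$ and $l=50$. But $\rho(50)=2$.

For type $\Ctype3$, six mirrors have multiplicity $m_1\in\{1,2,4,8\}$ and three have multiplicity $m_2$. So $l=6m_1+3m_2+2$, and $m_2$ is even. If $m_1$ is even too, then (I2) gives $m_1=m_2=2$ and $l=20$. So $m_1=1$ and $l=3m_2+8$. Then $5(m_2+1)\le5\rho(l)\le3m_2+8$, which is impossible for $m_2\geq2$.\qed

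\section{Reducible Weyl groups}\label{S:red}

In this section $\Gamma$ is reducible and $e\geq2$. There are two possibilities. Either $\Gamma=\Itype g$ with $g\geq3$, or $\Gamma=\Gamma_0\times\Atype1$. In the second case $\Atype1$ is generated by the reflection in a great circle, which we call the \emph{equator}, and $\Gamma_0$ fixes its poles. If there are several choices of equator, we take one of largest multiplicity.

\subsection{The associated isoparametric family}

\begin{proposition}\label{P:FKM}
We have $e=2$ and $\Gamma=\Gamma_0\times\Atype1$. There is a Clifford system $C=(P_0,\dots,P_m)$ on $\RR^{2l}$ such that $M_+$ is the leaf over the poles and $M_-$ is the union of the leaves over the equator.
\end{proposition}
\begin{proof}
Suppose that $\Gamma=\Itype g$ with $g\geq3$. Let $v$ be a corner, and let $c$ be the codimension of its leaf. By \eqref{E:focal}, the tubes around this leaf are isoparametric, with $e$ principal curvatures, all of multiplicity $c-1$. If $e\geq3$, then (I1) and (I2) give $n\le25$. So $e=2$ and $l=c$. If $g\in\{3,6\}$, then $c\le26$. If $g=4$, Proposition~\ref{P:corner} gives $c\le4\rho(l)-2$, against \eqref{E:rho}. So this case does not occur.

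Now let $\Gamma=\Gamma_0\times\Atype1$. Let $v$ be the image of the poles in $X$, let $b$ be the codimension of the leaf $L_v$ over $v$, and let $a-1$ be the multiplicity of the equator. By \eqref{E:focal}, the focal points of $L_v$ lie at the multiples of $\pi/2e$, with multiplicities alternating between $a-1$ and $b-1$. So the tubes around $L_v$ are isoparametric, with $2e$ principal curvatures. By (I1), $e=2$. Then $l=a+b-1$, and (I2) provides a Clifford system. Its focal submanifolds are $L_v$ and the preimage of the equator, and the latter has codimension $a$.

It remains to exclude that $M_+$ is the preimage of the equator. In that case $a=m+1\le\rho(l)+1$.
\begin{itemize}
\item If $|\Gamma_0|\le4$, then $b\le2a$ by the choice of the equator. So $l\le3\rho(l)+2$.
\item If $v$ has order $3$ or $6$, then $b\le26$. So $l\le\rho(l)+26$.
\item If $v$ has order $4$, then $b\le4\rho(l)-2$ by Proposition~\ref{P:corner}. So $l\le5\rho(l)-2$.
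\end{itemize}
Each of these contradicts \eqref{E:rho}, since $l>32$.
\end{proof}

Note that $5m\le l$ by \eqref{E:rho}. The mirrors of $\Gamma_0$ have total multiplicity $b-2=m-1$.

\subsection{The horizontal planes}
Let $p\notin M_+$ be a regular point. It has a unique expression $p=\gamma(t_0)$ with $0<t_0<\pi/4$, where
\[
\gamma(t)=\cos t\,q+\sin t\,P_wq,\qquad q\in M_+,\quad |w|=1 .
\]
The geodesic $\gamma$ is horizontal and regular. Since $y(0)$ is normal to $M_+$, we have $y(0)=P_{w'}q$ for a unit vector $w'\perp w$. By Corollary~\ref{C:xi},
\[
y(t)=\cos t\,P_{w'}q+\sin t\,\xi .
\]

\begin{lemma}\label{L:sign}
There is a sign $\varepsilon$, independent of $p$, such that $\xi=\varepsilon P_{w'}P_wq$.
\end{lemma}
\begin{proof}
By Corollary~\ref{C:xi}, $\xi$ is normal to $M_+$ at the points $P_wq$ and $P_{w'}q$. It is also orthogonal to $q$. Hence
\[
\xi=P_hP_wq=P_{h'}P_{w'}q
\]
for unit vectors $h\perp w$ and $h'\perp w'$. Put $\varepsilon=\langle\xi,P_{w'}P_wq\rangle$. Then $h=\varepsilon w'+h_0$ and $h'=-\varepsilon w+h_0'$, with $h_0,h_0'$ orthogonal to $w$ and $w'$. It follows that $P_{h_0}P_wq=P_{h_0'}P_{w'}q$.

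Suppose that $h_0\neq0$, and rescale $h_0$ and $h_0'$ to unit length. Then
\[
\langle q,P_wP_{h_0}P_{h_0'}P_{w'}q\rangle=1 .
\]
The component of $h_0'$ along $h_0$ contributes nothing here, because $P_wP_{w'}$ is skew-symmetric. So $h_0'\perp h_0$, and $q$ is an eigenvector of the symmetric involution $P_wP_{h_0}P_{h'_0}P_{w'}$.

Up to sign, this involution depends only on a $4$-plane in $\RR^{m+1}$. It anticommutes with $P_w$, so its eigenspaces have dimension $l$. The eigenvectors of all such involutions therefore form a semialgebraic cone of dimension at most $l+4(m-3)$. Since $5m\le l$, this is less than $2l-m-1$, the dimension of the cone over $M_+$.

So for a dense set of points $p$ we have $h_0=0$, and then $\varepsilon=\pm1$. The number $\varepsilon$ does not depend on the sign of $y$, and it is a continuous function on the connected set of regular points outside $M_+$. Hence it is constant, equal to $1$ or $-1$.
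\end{proof}

\begin{lemma}\label{L:plus}
We have $\varepsilon=1$.
\end{lemma}
\begin{proof}
Suppose that $\varepsilon=-1$. Then
\[
\gamma(\tfrac\pi4)=\tfrac1{\sqrt2}(q+P_wq),\qquad y(\tfrac\pi4)=\tfrac1{\sqrt2}P_{w'}(q-P_wq),
\]
and both vectors are fixed by $P_w$. Every point of $M_-$ that does not lie over a corner has the form $\gamma(\frac\pi4)$. The leaf $L$ through it is a hypersurface of $M_-$, and $y(\frac\pi4)$ is a unit normal of $L$ in $M_-$. We have just seen that this normal is tangent to $\sph_w$.

Hence $H=L\cap\sph_w$ is a hypersurface of $\sph_w\cong\sph^{l-1}$, and its normal geodesics are horizontal and project to the equator. Let $\beta$ be one of them. Counted with multiplicity, $H$ has $l-2$ focal points along $\beta|_{(0,\pi)}$.

The endpoint map of $H$ at time $s$ is a restriction of the endpoint map $L\to L_{\beta(s)}$ taken inside $M_-$. The latter is a local diffeomorphism if $\beta(s)$ does not lie over a corner, since it is inverted by the reverse geodesics. If $\beta(s)$ lies over a corner with an edge of multiplicity $m_i$, it is a submersion with $m_i$-dimensional fibres. In time $\pi$ the projection of $\beta$ goes once around the equator, and so crosses each mirror of $\Gamma_0$ twice. Therefore $l-2\le2(m-1)$, contradicting $5m\le l$.
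\end{proof}

\begin{theorem}\label{T:red}
We have $\fol=\fol_0\circ\fol_C$, where $\fol_0$ is the infinitesimal foliation at any point $q\in M_+$, transferred to $\sph^m$ by $w\mapsto P_wq$.
\end{theorem}
\begin{proof}
By Lemmas~\ref{L:sign} and~\ref{L:plus}, $y(t)=P_{w'}\gamma(t)$. Moreover $\gamma'(t)$ lies in the span of $\gamma(t)$ and $P_w\gamma(t)$ for $0<t<\pi/4$. So at every regular point $p\notin M_+$, the horizontal plane of $\fol$ is contained in the span of $p,P_0p,\dots,P_mp$. It is therefore orthogonal to the fibre of $\pi_C$ through $p$.

By continuity, every polynomial that is constant on the leaves has zero derivative along the fibres of $\pi_C$. These fibres are connected, and such polynomials separate the leaves \cite{LR18}. Hence each leaf is a union of fibres.

Now fix $q\in M_+$. We have $\pi_C(\cos t\,q+\sin t\,P_wq)=\sin(2t)\,w$, so these points meet every fibre as $t$ ranges over $[0,\pi/4]$. For $t>0$, two of them lie in the same leaf of $\fol$ exactly when they have the same $t$ and their directions $w$ lie in the same leaf of $\fol_0$. This is the definition of $\fol_0\circ\fol_C$.
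\end{proof}

\subsection{Concluding the proof}

\begin{proof}[Proof of the Main Theorem]
By Lemma~\ref{L:disc} and Theorem~\ref{T:good}, the leaf space is a good orbifold. By Proposition~\ref{P:round}, it has constant curvature $e^2$. If $e=1$, then $\fol$ is polar by Corollary~\ref{C:xi}. If $e\geq2$, then the Weyl group is reducible by Theorem~\ref{T:irred}, and $\fol$ is a composed foliation by Theorem~\ref{T:red}. The entries of Table~\ref{T:cases} follow from Proposition~\ref{P:FKM}, since $\Gamma_0$ is the Weyl group of $\fol_0$ and the equator has multiplicity $a-1=l-m-1$.
\end{proof}

\end{document}
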